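\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{secnumber}[theorem]{}
\numberwithin{equation}{theorem}

\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\bK}{\overline K}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bO}{\mathbb O}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
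\newcommand{\cA}{\mathcal A^\dagger}
\newcommand{\tJ}{\widetilde J}
\newcommand{\cl}{\check\lambda}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rH}{H}

\title{Frobenius structures on rigid connections at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a cohomologically rigid $G$-connection on an open subset of $\PP$, with rational exponents and arbitrary irregular singularities, has a $p$-adic Frobenius structure if and only if it is solvable. Nothing is assumed about $p$ or about the reduction of the singularities. We then construct Frobenius structures on $\theta$-connections and Airy connections at every prime. This removes the restrictions on $p$ from a theorem of Xu and Yi, and replaces their conditions on Kac coordinates by rigidity alone. When $p$ divides $h+1$, where $h$ is the Coxeter number, the Airy connection has to be normalized differently, and we find the optimal normalization.
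\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rigid connections on the projective line}

\begin{secnumber}
Let $p$ be a prime, $\bK$ an algebraic closure of $\bQ_p$ and $\cO$ its ring of integers. Choose $\pi\in\bQ_p(\mu_p)$ with $\pi^{p-1}=-p$. Let $G$ be a split connected reductive group over $\bZ$, with Lie algebra $\fg$, Borel pair $T\subset B$, roots $\Phi$ and Weyl group $W$.

Consider a $G$-connection $E$ on an affine open subset $j:U=\PP-S\to\PP$ over $\bK$. We call $E$ \emph{cohomologically rigid} if $\rH^1(\PP,j_{!*}E(\fg))=0$. This means that an $E(\fg)$-valued $1$-form on $U$ is exact as soon as it is formally exact at each point of $S$. We call $E$ \emph{physically rigid} if its formal types at $S$ determine it. It has \emph{rational exponents} if its formal monodromies are quasi-unipotent.

The connection $E$ is \emph{solvable} if its solutions at a generic point of the circle $|x|=1$ converge on an open disc of radius $1$. Let $q$ be a power of $p$ such that $S$ reduces into $\PP(\mathbb F_q)$, and put $F_q(x)=x^q$. A \emph{Frobenius structure} is an isomorphism $F_q^*E\simeq E$ on a strict neighbourhood of the complement of the residue discs that meet $S$. By an argument of Dwork, only a solvable connection can have one.
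\end{secnumber}

\begin{secnumber}\textbf{$\theta$-connections.}\label{intro:theta}
Let $G$ be almost simple, with highest root $\beta$. Take an integer $m\ge2$ and a dominant cocharacter $\cl$ of the adjoint torus such that the Kac coordinate $s_0=m-\langle\beta,\cl\rangle$ is nonnegative. Write $\fg=\bigoplus\fg(l)$ for the grading by $\cl$, and $\fg=\bigoplus\fg_i$ for its reduction modulo $m$. Let $G_0$ be the connected subgroup with Lie algebra $\fg_0$. To $X=X_1+X_{1-m}\in\fg_1=\fg(1)\oplus\fg(1-m)$ and $\lambda\in\bK^\times$, Yun and Chen \cite{Chen} attach the connection
\[
\Theta(X,\lambda)=d+(X_1+\lambda^mX_{1-m}x)\frac{dx}x .
\]
The vector $X$ is \emph{stable} if its $G_0$-orbit is closed and its stabilizer is finite. For stable $X$ and $s_0\ge1$, the connection is cohomologically rigid. For $s_0=0$, rigidity depends on the position of $X$ in its orbit (see \ref{sss:rigid}).
\end{secnumber}

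\begin{secnumber}\textbf{Airy connections.}
Take for $m$ the Coxeter number $h$, and for $\cl$ the half sum $\check\rho$ of the positive coroots. Then $X\in\fg_1$ is stable when all its coordinates in a Chevalley basis are nonzero. The associated Airy connection is
\[
\Ai(X,\lambda)=d+(X_1+\lambda^hX_{1-h}x)\,dx .
\]
\end{secnumber}

\subsection{Frobenius structures}

\begin{secnumber}\textbf{Main results.}
Dwork \cite{Dwork} found the Frobenius structure on the Bessel equation, and Xu and Zhu \cite{XZ} treated $\Theta(X,-\pi)$ for $m=h$. Xu and Yi \cite[Theorem 1.2.3]{XY} extended this, using the geometric Langlands correspondence and the work of Chen and Yi \cite{CY}. For $\Theta(X,-\pi)$ they assume that $p\nmid m$, that $X$ remains stable modulo $p$, and that $s_0=1$ both for $\fg$ and for its Langlands dual. For $\Ai(X,-\pi)$ they assume $p>h$. They also expect a Frobenius structure on any irregular rigid connection whose coefficients are suitable \cite[Remark 1.2.5]{XY}. Our first theorem confirms this under a condition that is also necessary.
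\end{secnumber}

\begin{theorem}[\S\ref{ss:gluing}]\label{t:general}
Let $p$ be any prime, and let $E$ be a cohomologically rigid $G$-connection with rational exponents. Then $E$ has a Frobenius structure for some $q$ if and only if it is solvable.
\end{theorem}

Here singular points may lie in the same residue disc, and $p$ may divide the ramification indices of the formal types.

For the two families above we prove solvability, and we show that one can take $q=p$. Let $\cA$ be the ring of power series, over finite extensions of $\bQ_p$, with radius of convergence $>1$. Fix an automorphism $\sigma$ of $\bK$ over $\bQ_p(\mu_{p^\infty})$ that lifts the $p$-th power map of the residue field. For $A\in\fg(\bK[x])$, put $\nabla_A=d+A\,dx/x$, and consider the equation
\begin{equation}\label{eq:F}
\Ad_\varphi A(x)-x\frac{d\varphi}{dx}\varphi^{-1}=p\,A^\sigma(x^p),\qquad\varphi\in G(\cA).\tag{F}
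\end{equation}
If $A$ is defined over $\bQ_p(\mu_p)$, then $A^\sigma=A$, and \eqref{eq:F} for $-A$ is the equation of \cite[Theorem 1.2.3]{XY}.

\begin{theorem}[\S\ref{s:application}]\label{t:main}
Let $p$ be any prime, $X\in\fg_1(\cO)$ and $0<|\lambda|\le|\pi|$. Equation \eqref{eq:F} has a solution for each of the following connections.

\textnormal{(i)} $\Theta(X,\lambda)$, if $s_0\ge1$. The vector $X$ is arbitrary, and the grading need not have stable vectors.

\textnormal{(ii)} $\Theta(X,\lambda)$ for any $s_0$, if $X$ is stable and the connection is cohomologically rigid. Every stable vector has a $G_0(\cO)$-conjugate with this property.

\textnormal{(iii)} $\Ai(X,\lambda)$ with $X$ stable, if $p\nmid h+1$ or $|\lambda|\le|\pi|^{1+1/h}$.

Conversely, suppose that $p\mid h+1$ and that the coordinates of $X$ are units. Then for $|\lambda|>|\pi|^{1+1/h}$ the connection $\Ai(X,\lambda)$ has no Frobenius structure, for any $q$.
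\end{theorem}

\begin{secnumber}
The proofs have four steps.

(i) A solvable rigid connection has quasi-unipotent $p$-adic local monodromy (Theorem \ref{t:qu}). No Frobenius structure is available at this stage, so the $p$-adic exponents might be Liouville numbers. We show that an irrational exponent produces an almost horizontal section of $E(\fg)$ that rigidity forbids.

(ii) We glue $F_q^*E$ to $E$ along the singular discs and apply rigidity. The gluing is the one that Xu and Yi use for physical rigidity \cite[Theorem 6.1.2]{XY}.

(iii) In our examples the local monodromy is defined over $\bQ_p(\mu_{p^\infty})$ up to conjugacy, for group-theoretic reasons. This gives $q=p$ without computing the wild inertia.

(iv) Solvability follows from an integral Frobenius descent, in the manner of Christol and Dwork \cite{CD}.
\end{secnumber}

\begin{rem}
(i) The idea that Frobenius permutes a finite set of rigid objects is due to Esnault and Groechenig \cite{EG20,EG25}, who treat regular singularities with good reduction. For $\GL_n$ and regular singularities, Crew \cite{Crew} obtained Frobenius structures from rigidity and overconvergence under additional hypotheses.

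(ii) The last assertion of Theorem \ref{t:main} shows that $p=h+1$ must be excluded from the Airy case of \cite[Theorem 1.2.3]{XY}. For $\SL_2$ and $p=3$ this can be seen directly. The equation $f''=\pi^2xf$ has the solution $\sum_k(-1)^kx^{3k}/(k!\cdot2\cdot5\cdots(3k-1))$, whose radius of convergence is $3^{-1/6}<1$.

(iii) We allow a finite extension of scalars in \eqref{eq:F}. This is needed in general: for $\Theta$ with $G=\SL_2$ and $m=2$, the matrix $\varphi(0)$ has an eigenvalue $\pm\sqrt p$. Unlike \cite{XY}, we do not identify our $F$-isocrystals with Hecke eigenvalues.
\end{rem}

\subsection{Organisation of the paper}
Section \ref{s:review} collects the facts on $p$-adic differential equations that we use. Section \ref{s:local} contains step (i), and Section \ref{s:Frobenius} contains steps (ii) and (iii). Section \ref{s:application} carries out step (iv) and proves Theorem \ref{t:main}.

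\section{Review of $p$-adic differential equations}\label{s:review}

\subsection{Solvable and quasi-unipotent modules}

\begin{secnumber}\label{sss:radius}
Let $R(M)\le1$ be the generic radius of convergence of a differential module $M$ on $|x|=1$. If $x\,d/dx$ acts on some basis by a matrix of norm $\le1$, then $R(M)\ge|\pi|$. Moreover \cite[Lemma 10.3.2]{Ked22},
\begin{equation}\label{eq:radius}
R(F_p^*M)\ge\min\{R(M)^{1/p},\,pR(M)\}.
\end{equation}
In particular a Frobenius structure forces $R(M)=1$. A solvable connection $E$ defines an overconvergent $G$-isocrystal $E^\dagger$. Frobenius pullback is an autoequivalence of the category of overconvergent isocrystals \cite{Lazda}.
\end{secnumber}

\begin{secnumber}
Let $\cR$ be the Robba ring of an $\mathbb F_q$-rational residue disc, with coefficients in finite extensions of $\bQ_p$. Let $I$ be the corresponding inertia group in characteristic $p$. A differential module over $\cR$ is \emph{quasi-unipotent} if it becomes unipotent on the \'etale cover attached to some open subgroup of $I$. Taking solutions on these covers, with a logarithm adjoined, identifies such modules with representations of $I\times\mathbb G_a$ \cite{Andre}. So quasi-unipotent $G$-connections are classified by conjugacy classes of pairs $(\rho,N)$, where $\rho:I\to G(\bK)$ has finite image and $N\in\fg^\rho$ is nilpotent.

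Let $\phi$ act by $x\mapsto x^q$, and on constants by a lift $\sigma_q$ of the $q$-th power map. It extends to the \'etale covers and commutes with $I$. It therefore induces a $\sigma_q$-linear, $I$-equivariant bijection on solutions, which rescales $N$. Since $N$ is conjugate to its nonzero multiples under the reductive group $Z_G(\rho)$, we have
\begin{equation}\label{eq:twist}
\phi^*(\rho,N)\simeq(\sigma_q\circ\rho,\ \sigma_q(N)).
\end{equation}
\end{secnumber}

\subsection{Exponents}

\begin{secnumber}
Let $M$ be a differential module of rank $n$ on an annulus over $\Cp$, with coordinate $z$, and put $D=\nabla_{z\,d/dz}$. The \emph{Robba condition} says that
\[
\tau^*v=\sum_{j\ge0}(\tau-1)^j\binom Djv
\]
converges for $|\tau-1|<1$. The operators $\tau^*$ are then semilinear over $z\mapsto\tau z$. They commute with $D$ and with tensor operations.

On a closed annulus, $\binom Dj$ has norm $O(j^{n-1})$ by the Dwork--Robba bounds \cite[Chapter 18]{Ked22}. Let $\Delta_k$ be the smallest closed disc containing $\mu_{p^k}$. Using $\binom Dj=\frac1j\binom{D-1}{j-1}D$, we obtain a constant $C$ such that
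\begin{equation}\label{eq:taylor}
|\tau^*v|\le e^{Ck}|v|,\qquad|\tau^*v-v|\le e^{Ck}|Dv|\qquad(\tau\in\Delta_k).
\end{equation}
\end{secnumber}

\begin{theorem}\label{t:review}
\textnormal{(i) (Kedlaya \cite[Theorem 3.8.21]{Ked15})} A solvable differential module over the Robba ring satisfies the Robba condition on the \'etale cover attached to some open normal subgroup of $I$.

\textnormal{(ii) (Christol--Mebkhout, Dwork; \cite[Theorem 13.5.5]{Ked22})} On a closed annulus, a module with the Robba condition has an \emph{exponent} $a\in\bZ_p^n$. This means that for each $k$ there are sections $v_1,\dots,v_n$ with
\[
\zeta^*v_i=\zeta^{a_i}v_i\qquad(\zeta\in\mu_{p^k}),
\]
whose matrix in a fixed basis has norm $\le e^{Ck}$ and has determinant of norm $\ge1$ at every radius.

\textnormal{(iii) (Christol--Mebkhout; \cite[Theorem 13.6.1]{Ked22})} On an open annulus, a module with the Robba condition and with rational exponents on its closed subannuli becomes unipotent on a tame cover.
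\end{theorem}

In (ii), the zeros of the determinant form $\mu_{p^k}$-orbits, while the bounds allow only $O(k)$ zeros on a slightly smaller annulus. For large $k$ the $v_i$ are therefore a basis there, and the inverse matrix also has norm $e^{O(k)}$.

\section{Local monodromy of rigid connections}\label{s:local}

\subsection{Resonances}

\begin{theorem}\label{t:qu}
Let $E$ be solvable and cohomologically rigid, with rational exponents. Then $E$ is quasi-unipotent over the Robba ring of every residue disc.
\end{theorem}

\begin{secnumber}\label{sss:setup}
We work over $\Cp$. Trivialize the bundle and fix a faithful representation $V$ of dimension $n$. As $G$ is reductive, $\fg$ is the annihilator in $\End V$ of finitely many $G$-invariant tensors. These tensors are horizontal.

Choose a coordinate $t$ in which the disc is $|t|<1$. Enlarging $S$ does not affect the hypotheses, so we assume that $S$ contains $t=0$ and $t=\infty$. Let $J$ be a closed annulus near the boundary of the disc, disjoint from $S$. By Theorem \ref{t:review}(i), there is a Galois cover of annuli $\tJ\to J$, with group $\Gamma$, on which $E(V)$ satisfies the Robba condition. If $z$ is the coordinate on $\tJ$, then $|t|=|z|^{\sharp\Gamma}$. Let $a\in\bZ_p^n$ be an exponent on $\tJ$. By Theorem \ref{t:review}(iii), it suffices to show that $a$ is rational.

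Since $E$ has rational exponents, there is an integer $b\ge1$ with the following property. At each $s\in S$, in a $b$-th root $z_s$ of a local coordinate, $E(V)$ is formally equivalent to
\begin{equation}\label{eq:formal}
d+dQ_s+N_s\,dz_s/z_s .
\end{equation}
Here $Q_s$ is diagonal with entries in $z_s^{-1}\Cp[z_s^{-1}]$, and $N_s$ is a constant nilpotent matrix commuting with $Q_s$. Formal solutions of an equation with rational exponents converge $p$-adically near the singular point \cite{Clark,Bal}. So the equivalence holds on a small closed annulus $J_s$ around $s$.

Write $\PP=D_+\cup D_-$, where $D_\pm$ are closed discs with intersection $J$. Let $Y_\pm$ be obtained from $D_\pm$ by removing the open discs enclosed by the annuli $J_s$.
\end{secnumber}

\begin{secnumber}
Fix a constant larger than $p^2b$ and than the degrees of the tensors above. Let $\Lambda\subset\bZ^n$ be the finite set of vectors whose entries are bounded by this constant. Given integers $k\ge 2$ and $L$, call $\nu\in\Lambda$ \emph{resonant} if $\nu\cdot a$ is congruent modulo $p^k$ to an integer in $[-L,L]$.
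\end{secnumber}

\begin{prop}\label{p:span}
There is an integer $C_0$ such that, for all large $k$ and $L=C_0k$, the resonant vectors span $\bQ^n$.
\end{prop}

This implies Theorem \ref{t:qu}. Indeed, by Cramer's rule there is an integer $b_1\ge1$, independent of $k$, such that $b_1a_i\equiv n_k\pmod{p^k}$ with integers $n_k=O(k)$. Since $n_{k+1}\equiv n_k\pmod{p^k}$, the sequence $n_k$ is eventually constant. Hence $b_1a_i\in\bZ$.

\subsection{Almost horizontal idempotents}

\begin{secnumber}
In the rest of this section, $C$ and $c$ denote positive constants independent of $k$ and $L$, and $k$ and $L/k$ are large. The symbol $O(k)$ denotes an ordinary integer in $[-Ck,Ck]$.

A quantity is \emph{moderate} if its norm is at most $e^{Ck}$. It is \emph{negligible} if its norm is at most $e^{Ck-cL}$. We write $\approx$ for equality up to a negligible term. A section $\xi$ is \emph{almost horizontal} if it is moderate and $\nabla\xi\approx0$. We shall shrink the annuli and $Y_\pm$ a bounded number of times, by fixed amounts, without changing notation. For example, a moderate Laurent series with no terms of degree in $[-L,L]$ becomes negligible after shrinking.

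For each proper subspace of $\bQ^n$ spanned by elements of $\Lambda$, fix a nonzero integral vector orthogonal to it. Suppose that the resonant vectors do not span $\bQ^n$. Then one of these finitely many vectors, say $\ell$, is orthogonal to all resonant vectors. Take the basis $v_i$ of level $k$ from Theorem \ref{t:review}(ii), and define an endomorphism $\eta$ of $E(V)$ on $\tJ$ by
\[
\eta(v_i)=\ell_iv_i .
\]
For $K\subset\{1,\dots,n\}$, put $a_K=\sum_{i\in K}a_i$ and $\ell_K=\sum_{i\in K}\ell_i$.
\end{secnumber}

\begin{lemma}\label{l:eta}
The endomorphism $\eta$ and its spectral projectors are almost horizontal. Up to a negligible term, $\eta$ takes values in $\fg$. Every almost horizontal endomorphism $\xi$ on $\tJ$ satisfies $[\eta,\xi]\approx0$.
\end{lemma}

\begin{proof}
Express a moderate $\mu_{p^k}$-invariant tensor in the basis $v_i$. A component of weight $\nu\in\Lambda$ involves only powers $z^j$ with $j\equiv-\nu\cdot a\pmod{p^k}$. If $\nu\cdot\ell\ne0$, then $\nu$ is not resonant, so this component is negligible. Thus $\eta$ annihilates the tensor up to a negligible term.

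Applied to the tensors defining $\fg$, this gives the second assertion. By \eqref{eq:taylor}, $\xi$ differs negligibly from its average over $\mu_{p^k}$, which gives the third. Finally, $D$ commutes with $\mu_{p^k}$. The same argument shows that the $(i,j)$ entry of its matrix is negligible when $\ell_i\ne\ell_j$, which gives the first assertion.
\end{proof}

\begin{secnumber}\label{sss:det}
Let $Y$ be one of our annuli or one of $Y_\pm$. Let $\Pi$ be an almost horizontal idempotent endomorphism of $E(V)$ on $Y$, of rank $r$. The functions on $Y$ form a principal ideal domain, so $\bigwedge^r\Pi=w\otimes w^*$ for a section $w$ and a dual section $w^*$ with $w^*(w)=1$.

We may take $w$ and $w^*$ moderate, and we always do so. To see this, let $y$ run over the Shilov boundary of $Y$. The vectors $(\log|u|_y)_y$, for $u$ a rational function without zeros or poles on $Y$, form a cocompact subgroup of the ambient real vector space. After multiplying $w$ by such a unit, the numbers $\log|w|_y$ are bounded, and $|w|_y|w^*|_y$ is moderate. Put
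\[
\omega=w^*(\nabla w).
\]

On each annulus, fix an interior radius outside $p^\bQ$. The Laurent series that converge at this radius form a field $\cH$. Since $w^*(w)=1$, in each of the bases used below some coordinate $w_K$ of $w$ has a moderate inverse in $\cH$. The residue of $dw_K/w_K$ is the degree of the dominant monomial of $w_K$. As $w_K$ is moderate on the whole annulus, we get
\begin{equation}\label{eq:degree}
\Res(dw_K/w_K)=O(k).
\end{equation}
\end{secnumber}

\begin{lemma}\label{l:singular}
For $\Pi$ as above on $J_s$, we have $b\Res_{J_s}\omega\approx O(k)$.
\end{lemma}

\begin{proof}
Pass to the coordinate $z_s$, which multiplies residues by $b$, and to the form \eqref{eq:formal}. Consider a block of $\End V$ on which $\ad Q_s\ne0$. Since $J_s$ is small, the term $\ad(dQ_s)$ dominates $\nabla$ there, so this block of $\Pi$ is negligible. On the other blocks, $\nabla$ acts on the coefficient of $z_s^j$ by $j+\ad N_s$. For $j\ne0$, the inverse of this operator grows at most polynomially in $j$.

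Hence $\Pi$ differs negligibly from a constant matrix commuting with $Q_s$. It follows that $d\Pi\approx0$ and $[N_s,\Pi]\approx0$. Now
\[
\omega=w^*(dw)+\Tr(\Pi\,dQ_s)+\Tr(\Pi N_s)\,dz_s/z_s .
\]
The second term has negligible residue. The third is negligible because $(\Pi N_s)^n\approx0$. From $d\Pi\approx0$ we get $dw\approx w^*(dw)\,w$, so $w^*(dw)\approx dw_K/w_K$. We conclude by \eqref{eq:degree}.
\end{proof}

\begin{lemma}\label{l:Robba}
For $\Pi$ as above on $\tJ$, there is a subset $K\subset\{1,\dots,n\}$ such that
\[
\Tr(\eta\Pi)\approx\ell_K\ \text{ in }\cH,\qquad\Res_{\tJ}\omega\equiv a_K+O(k)\pmod{p^{k-2}}.
\]
\end{lemma}

\begin{proof}
Choose $w_K$ as in \ref{sss:det}, for the basis of exterior products of the $v_i$. Since $[\eta,\Pi]\approx0$, we have $\eta w\approx\Tr(\eta\Pi)w$, where $\eta$ acts as a derivation. The $K$-th coordinate of this relation gives the first assertion.

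For $\tau\in\Delta_k$ put $u(\tau)=w^*(\tau^*w)$. By \eqref{eq:taylor}, we have $\tau^*(w\otimes w^*)\approx w\otimes w^*$. Therefore
\[
\tau^*w\approx u(\tau)w,\qquad u(\tau)\cdot(\tau^*w^*)(w)\approx1 .
\]
In particular, $u$ is an invertible analytic function on the disc $\Delta_k$ over $\cH$. Choose an integer $a'\equiv a_K\pmod{p^k}$ and put
\[
g(\tau)=\tau^{-a'}u(\tau)\,w_K(z)/w_K(\tau z).
\]
This function is invertible and $g(1)=1$, so it has norm $1$. For $\zeta\in\mu_{p^k}$, the $K$-th coordinate of $\zeta^*w$ is $\zeta^{a'}w_K(\zeta z)$. Hence $g(\zeta)\approx1$.

By Weierstrass division, $g-1=(\tau^{p^k}-1)g_1+g_2$, where $g_2$ is a polynomial of degree $<p^k$. Fourier inversion on $\mu_{p^k}$ shows that the coefficients of $g_2$ are negligible. The norm of $\tau^{p^k}-1$ on $\Delta_k$ is $p^{-p/(p-1)}$, so $|g_1|\le p^2$. Thus $|g'(1)|\le p^{2-k}$. On the other hand,
\[
g'(1)\,\frac{dz}z=\omega-a'\,\frac{dz}z-\frac{dw_K}{w_K}.
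\]
Taking residues and using \eqref{eq:degree} proves the second assertion.
\end{proof}

\subsection{The use of rigidity}

\begin{lemma}\label{l:MV}
Every almost horizontal section $\xi$ of $E(\fg)$ on $J$ is a sum $\xi_++\xi_-$, with $\xi_\pm$ almost horizontal on $Y_\pm$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a divisor with support $S$ that bounds the poles of the connection matrix. Splitting Laurent series, write $\xi=f_++f_-$ and $\nabla\xi=\epsilon_++\epsilon_-$. Here $f_\pm$ is moderate and holomorphic on $D_\pm$, and $\epsilon_\pm$ is a negligible section of $\fg\otimes\Omega^1(\Sigma)$ on $D_\pm$. Then
\[
\alpha=\nabla f_+-\epsilon_+=\epsilon_--\nabla f_-
\]
is a moderate element of the finite-dimensional space $\fg\otimes\rH^0(\PP,\Omega^1(\Sigma))$.

The class of $\alpha$ in the formal de Rham cohomology at $s\in S\cap D_\pm$ is that of $\mp\epsilon_\pm$. This class is computed by residues against formal horizontal sections of the dual connection. It thus depends on finitely many Laurent coefficients, and is negligible. By rigidity, a form whose formal classes all vanish is exact. Linear algebra in our finite-dimensional space now gives $\alpha\approx\nabla f$, with $f$ moderate in a fixed finite-dimensional space of sections on $U$. Take $\xi_+=f_+-f$ and $\xi_-=f_-+f$.
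\end{proof}

\begin{proof}[Proof of Proposition \ref{p:span}]
Project $\eta$ to $\fg$ by a $G$-equivariant projection, and sum over $\Gamma$. By Lemma \ref{l:eta}, this gives an almost horizontal section $\xi\approx\sum_{\gamma}\gamma^*\eta$ of $E(\fg)$ on $J$. We estimate $\Tr(\eta\xi)\in\cH$ in two ways.

Let $\Pi$ be a spectral projector of $\eta$ and let $\gamma\in\Gamma$. The forms $\omega$ and $\gamma^*\omega$ attached to $\Pi$ and $\gamma^*\Pi$ have the same residue. So the sets $K,K'$ given by Lemma \ref{l:Robba} satisfy $p^2(a_K-a_{K'})\equiv O(k)\pmod{p^k}$. For large $L/k$ the corresponding vector of $\Lambda$ is resonant, whence $\ell_K=\ell_{K'}$. Thus $\Tr(\eta\,\gamma^*\Pi)\approx\Tr(\eta\Pi)$, and
\begin{equation}\label{eq:positive}
\Tr(\eta\xi)\approx\sharp\Gamma\cdot\textstyle\sum_i\ell_i^2 .
\end{equation}
The right side lies in a fixed finite set of nonzero integers. Fix $\delta>0$ smaller than all their $p$-adic absolute values.

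Now write $\xi=\xi_++\xi_-$ by Lemma \ref{l:MV}. We claim that $|\Tr(\eta\xi_\pm)|\le\delta$. This contradicts \eqref{eq:positive} and so proves the proposition. We treat $\xi_+$, the other case being the same.

The functions $\Tr(\xi_+^i)$ have negligible differentials. After shrinking $Y_+$, the characteristic polynomial of $\xi_+$ therefore differs negligibly from a polynomial $P$ over $\Cp$. Group the roots of $P$ into disjoint closed discs of radius $\delta$, and choose a root $\mu$ in each. The corresponding idempotents modulo $P$ are polynomials with moderate coefficients. Their values at $\xi_+$ are almost horizontal, and idempotent up to a negligible term. Newton's method changes them negligibly into idempotents $\Pi_\mu$ on $Y_+$.

Let $\omega$ be the form on $Y_+$ attached to $\Pi_\mu$. The residue theorem and Lemma \ref{l:singular} give
\[
b\Res_{\tJ}\omega=\sharp\Gamma\sum_{s\in S\cap D_+}b\Res_{J_s}\omega\approx O(k).
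\]
So the set $K$ of Lemma \ref{l:Robba} satisfies $p^2b\,a_K\equiv O(k)\pmod{p^k}$. The corresponding vector is again resonant. Hence $\ell_K=0$ and $\Tr(\eta\Pi_\mu)\approx0$.

Finally, the eigenvalues of $\xi'=\xi_+-\sum\mu\Pi_\mu$ have absolute value $\le\delta$. By Lemma \ref{l:eta}, $\xi'$ differs negligibly from a matrix commuting with $\eta$, whose eigenvalues satisfy the same bound. As $\eta$ has integer eigenvalues, $|\Tr(\eta\xi')|\le\delta$. The claim follows.
\end{proof}

\section{Frobenius structures on rigid connections}\label{s:Frobenius}

\subsection{Gluing}\label{ss:gluing}

\begin{lemma}\label{l:finite}
There are only finitely many cohomologically rigid $G$-connections on $U$ with given formal types, up to isomorphism.
\end{lemma}

\begin{proof}
Identify $\bK$ with $\mathbb C$. Through their Stokes data, the connections with given formal types are the orbits of an algebraic group on a scheme of finite type; see \cite{BY} and \cite[\S3]{HJ}. This description is Tannakian. Hence a first order deformation of the Stokes data of $E'$ is an extension of the trivial connection by $E'(\fg)$ that splits formally at $S$. If $E'$ is cohomologically rigid, every such extension splits, so the orbit of $E'$ is open. There are finitely many open orbits.
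\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
Necessity was recalled in \ref{sss:radius}. Let $E$ be solvable. By Theorem \ref{t:qu}, it is given by a pair $(\rho,N)$ over the Robba ring of each singular residue disc. Choose a finite extension of $\bQ_p$ over which $E$, the points of $S$ and these pairs are defined, and let $\mathbb F_q$ be its residue field. By \eqref{eq:twist}, there are isomorphisms $F_q^*E\simeq E$ over these Robba rings.

Use their $i$-th iterates to glue $(F_q^*)^iE$, outside the singular discs, to $E$ inside them. By GAGA we obtain an algebraic connection $E_i$ on $U$ with the formal types of $E$ and with $E_i^\dagger\simeq(F_q^*)^iE^\dagger$.

We show that infinitely many $E_i$ are cohomologically rigid. Let $Z$ be the direct sum of the spaces of horizontal sections of $E(\fg)$ over the Robba rings. Let $Z'\subset Z$ consist of the horizontal sections of $E^\dagger(\fg)$, and let $Z''\subset Z$ consist of those that extend meromorphically to the discs. The local isomorphisms induce an automorphism $f$ of $Z$, and
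\[
\rH^0(U,E_i(\fg))=f^i(Z')\cap Z''.
\]
For every $i_0$, the Zariski closure of $\{f^i:i\ge i_0\}$ in $\GL(Z)$ is a group and so contains $1$. By semicontinuity, $h^0(E_i(\fg))\le h^0(E(\fg))$ for infinitely many $i$. The Euler characteristic $2h^0-h^1$ of the middle extension depends only on the formal types. So $h^1=0$ for these $i$.

By Lemma \ref{l:finite}, $E_i\simeq E_{i'}$ for some $i<i'$. Since $F_q^*$ is fully faithful, we conclude that $(F_q^*)^{i'-i}E^\dagger\simeq E^\dagger$.
\end{proof}

\subsection{Rationality of the local monodromy}
For $A\in\fg[x]=\fg(\bK[x])$, we now write $\nabla$ for the operator $x\,d/dx+\ad A$.

\begin{theorem}\label{t:qp}
Let $G$ be semisimple, and let $A\in\fg[x]$ with $A(0)$ nilpotent. Suppose that $\nabla_A$ is solvable and physically rigid on $\Gm$, has rational exponents, and satisfies
\begin{equation}\label{eq:R}
x\fg[x]\subset\nabla(\fg[x]).\tag{R}
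\end{equation}
Then \eqref{eq:F} has a solution.
\end{theorem}

We shall use Malcev's observation: in the Lie algebra of an algebraic group, two nilpotent elements are conjugate if they belong to $\mathfrak{sl}_2$-triples with the same neutral element. Indeed, both have an open orbit in the weight $2$ space under the centralizer of that element. We also need the following lemma.

\begin{lemma}\label{l:group}
Let $M$ be a split connected reductive group. Let $P\rtimes\langle c\rangle$ be a finite group, with $P$ a $p$-group and $c$ of order prime to $p$. Let $\rho:P\rtimes\langle c\rangle\to M(\bK)$ be a homomorphism with $\rho(c)\in M_{\rm der}$ and $[\fm,\fm]^\rho=0$. Then $\sigma\circ\rho$ is $M$-conjugate to $\rho$.
\end{lemma}

\begin{proof}
(i) We first treat the restriction to $P$. By a theorem of Borel and Serre, we may assume that $\rho(P)$ lies in the normalizer $N_T$ of the split torus $T$ of $M$. Put $T'=T[p^\infty]\,T(\bZ)$. Then $N_T(\bK)/T'$ is the semidirect product of the Weyl group with the uniquely $p$-divisible group $T(\bK)/T'$. The group $\rH^1(P,T(\bK)/T')$ vanishes. So $\rho(P)$ can be conjugated into $T[p^\infty]\,N_T(\bZ)$, which $\sigma$ fixes pointwise. Thus $\sigma\circ\rho$ is conjugate to a homomorphism $\rho'$ that agrees with $\rho$ on $P$.

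(ii) If a finite $p$-group $P$ acts on a connected reductive group $H$, then $H^P$ is reductive and $\pi_0(H^P)$ is a $p$-group. By induction, it suffices to check the latter for $P$ of order $p$. Write $H$ as the quotient of $Z(H)^\circ\times H_{\rm sc}$ by a finite central subgroup $F$. The group $H_{\rm sc}^P$ is connected, by Steinberg's theorem. The groups $\pi_0((Z(H)^\circ)^P)$ and $\rH^1(P,F)$ are killed by $p$. The assertion follows from the exact sequence of fixed points.

(iii) Let $Z$ be the centralizer of $\rho(P)$ in $M_{\rm der}$, and put $s=\rho(c)$, $s'=\rho'(c)$. Then $c^i\mapsto s'^is^{-i}$ is a cocycle with values in $Z$. Its image in $\pi_0(Z)$ is a coboundary, by (ii) and the Schur--Zassenhaus theorem. After conjugating $\rho'$ by $Z$, we may thus assume that $s's^{-1}\in Z^\circ$.

By hypothesis, $s$ fixes no nonzero vector of $\Lie Z$. An automorphism of a nonzero semisimple Lie algebra always fixes such a vector, so $Z^\circ$ is a torus. Its endomorphism $y\mapsto ysy^{-1}s^{-1}$ has finite kernel and is therefore surjective. Hence $s'=ysy^{-1}$ for some $y\in Z^\circ$, and $\rho'=y\rho y^{-1}$.
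\end{proof}

\begin{proof}[Proof of Theorem \ref{t:qp}]
As $A(0)$ is nilpotent, the first de Rham cohomology of the adjoint connection on $\Gm$ is $\fg[x]/\nabla\fg[x]$. Its formal cohomology at $0$ is $\fg/[A(0),\fg]$. Condition \eqref{eq:R} says that the former injects into the latter. So $\nabla_A$ is cohomologically rigid, and by Theorem \ref{t:qu} it is given by a pair $(\rho,N)$ over the Robba ring $\cR$ at $\infty$. We show that this pair is conjugate to its transform under $\sigma$.

Let $\xi$ be a horizontal section of the adjoint connection over $\cR$. For $f\in\fg[x]$, the Killing pairing $\langle\xi,\nabla f\rangle=x\frac d{dx}\langle\xi,f\rangle$ has no constant term. By \eqref{eq:R}, $\xi$ involves no negative power of $x$, so it is defined over $\cA$. Let $H\subset G$ be the Tannakian group of $\nabla_A$ over $\cA[1/x]$, for the fibre functor given by the solutions at $\infty$. We have shown that $\fg^{\rho,N}=\fg^H$. In particular, $H$ centralizes $N$.

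Let $H_1$ be a Levi factor of $H$ containing the finite group $\rho(I)$. Write $\fg=\fg^{H_1}\oplus V$, where $V$ is the sum of the nontrivial isotypic components. The nilpotent operator $\ad N$ preserves $V^\rho$, and its kernel there is $V\cap\fg^H=0$. Hence $V^\rho=0$, that is, $\fg^\rho=\fg^{H_1}$.

Choose a maximal torus $T_1$ of $Z_G(\rho)$ whose Lie algebra contains a neutral element for $N$. After conjugation, $T_1\subset T$. The Levi subgroup $M=Z_G(T_1)$ contains $H_1$, and $[\fm,\fm]^\rho=0$. A character of $M$, restricted to $H_1$, extends to $H$. It defines a rank one connection that is formally trivial at $0$, hence of the form $d+f\,dx$ with $f\in\cA$. For large $i$, the series $\exp(p^i\int f)$ is a unit of $\cA$. So the character has $p$-power order on $H_1$. It follows that the elements of $\rho(I)$ of order prime to $p$ lie in $M_{\rm der}$.

Lemma \ref{l:group} now gives $g\in M$ with $g(\sigma\circ\rho)g^{-1}=\rho$. The neutral element is rational and central in $\fm$, so it is fixed by $\sigma$ and by $g$. By Malcev's observation, $\Ad_g\sigma(N)$ and $N$ are conjugate under $Z_G(\rho)$, as required.

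By \eqref{eq:twist}, the connection with matrix $pA^\sigma(x^p)$ is isomorphic to $\nabla_A$ over $\cR$. Glue it, on a disc of radius $>1$, to $\nabla_A$ on $|x|>1$. The resulting algebraic connection has the formal type of $\nabla_A$ at $\infty$. Its residue $p\,\sigma(A(0))$ is conjugate to $A(0)$, because nilpotent orbits in a split group are stable under scaling and under $\sigma$. Physical rigidity gives a solution $\varphi\in G(\cA[1/x])$ of the equation. Since both residues are nilpotent, $\varphi^{\pm1}$ has no pole at $0$.
\end{proof}

\section{Application to $\theta$-connections and Airy connections}\label{s:application}

\subsection{Frobenius antecedents}
Give $\fg(\Cp)$ the norm defined by $\fg(\bZ)$. For rational $\kappa>0$, call a series $A=\sum_{j\ge0}A_jx^j$ \emph{$\kappa$-bounded} if $|A_j|\le|\pi|^{\kappa j}$ for all $j$.

\begin{lemma}\label{l:descent}
Let $A$ be $\kappa$-bounded, with $A_0$ nilpotent.

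\textnormal{(i)} On $|x|\le1$, $A$ is gauge equivalent to $\tilde A(x^p)$, where $\tilde A$ is $p\kappa$-bounded and $\tilde A_0=A_0$.

\textnormal{(ii)} Let $\fg=\bigoplus\fg^{(j)}$ be a $\bZ/n$-grading defined by a cocharacter of the adjoint torus. If $A_j\in\fg^{(j)}$ for all $j$, one can take $\tilde A_j\in\fg^{(pj)}$.

\textnormal{(iii)} Let $g\in G(\cO_{\Cp})$, and let $v$ be a rational cocharacter of $T$ such that all weights of $v$ in $\Ad_g\tilde A_j$ are $\ge1-\kappa j$. Then $A'=p^{-1}\Ad_{p^vg}\tilde A$ is $\kappa$-bounded, and $\nabla_A\simeq F_p^*\nabla_{A'}$ on $|x|\le1$.
\end{lemma}

\begin{proof}
Put $y=\pi^\kappa x$, so that $A$ is an integral power series in $y$. For integral $\xi\in\fg$, there is an element of $G(\cO_{\Cp}[[y]])$ congruent to $1+y^j\xi$ modulo $y^{j+1}$. One takes a product of root elements and of cocharacters evaluated at series $1+cy^j$. It changes $A$ by $-y^j(j+\ad A_0)\xi$ modulo $y^{j+1}$. If $p\nmid j$, the operator $j+\ad A_0$ has an integral inverse. We can therefore remove all terms $y^j$ with $p\nmid j$, one after another. This proves (i).

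In (ii) we have $\xi\in\fg^{(j)}$, and the chosen elements preserve the condition on the coefficients. Assertion (iii) follows from $|\pi|^{p\kappa j}=|p|^{\kappa j}|\pi|^{\kappa j}$.
\end{proof}

\begin{secnumber}\label{sss:iterate}
Suppose that every $A$ in some set of $\kappa$-bounded series has an antecedent $A'$ in the same set. By \ref{sss:radius}, the generic radius is then at least $|\pi|^{1/p^i}$ for every $i$. So all connections in the set are solvable.
\end{secnumber}

Take a grading as in \ref{intro:theta}. Let $\cN$ be the set of $e\in\fg$ such that for every $f\in\fg$ there is $g\in G$ with
\begin{equation}\label{eq:cone}
\Ad_ge\in\fg(\ge1),\qquad\Ad_gf\in\fg(\ge1-m).
\end{equation}
It is a $G$-stable cone of nilpotent elements. If $s_0\ge1$, then $\fg(\ge1-m)=\fg$, so $\cN\supset\fg(1)$.

\begin{prop}\label{p:solvable}
If $A$ is $m$-bounded and $A_0\in\cN$, then $\nabla_A$ is solvable.
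\end{prop}

\begin{proof}
Choose $g$ satisfying \eqref{eq:cone} for $e=\tilde A_0$ and $f=\tilde A_1$. Both subspaces are $B$-stable and the flag variety is proper, so we may take $g$ integral. For $j\ge2$, all weights of $\cl$ are $\ge1-mj$. So Lemma \ref{l:descent}(iii) applies with $v=\cl$, and $A'_0\in\cN$. We conclude by \ref{sss:iterate}.
\end{proof}

\subsection{Rigid $\theta$-connections}
From now on we absorb $\lambda^m$ into $X_{1-m}$, which preserves stability. Thus $\Theta(X)$ has matrix $A_X=X_1+xX_{1-m}$. Under the hypotheses of Theorem \ref{t:main}, this matrix is $m$-bounded.

\begin{secnumber}\label{sss:rigid}
Let $X$ be stable. Then $X$ is regular semisimple, and the grading acts on its centralizer through a regular elliptic element $w\in W$ of order $m$. Moreover $\dim\fg_0=\sharp\Phi/m$ \cite{RLYG}. In the adjoint group, the pullback of $\Theta(X)$ by $x=u^m$ is formally equivalent at $\infty$ to $d+mX\,du$ \cite{Chen}. So the exponents are rational. The adjoint connection has irregularity $\sharp\Phi/m$ and no formal cohomology at $\infty$.

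By the Euler characteristic formula, $\fg[x]/\nabla\fg[x]$ has dimension $\dim\fg_0$. This space surjects onto $\fg/[X_1,\fg]$. Hence
\begin{equation}\label{eq:dim}
\dim\fg^{X_1}\le\dim\fg_0,
\end{equation}
and equality is equivalent both to cohomological rigidity and to \eqref{eq:R}. Since $\ad X_1$ maps $\fg(\ge0)$ to $\fg(\ge1)$, we have $\dim\fg^{X_1}\ge\dim\fg(0)$. So equality holds if $s_0\ge1$.

Take $w$ of minimal length $\sharp\Phi/m$ in its conjugacy class. The description of Stokes data in \cite{HJ} shows that the monodromy of $\Theta(X)$ is conjugate into $BwB$. By Lusztig \cite[Theorems 0.4, 0.7]{Lus11}, there is a smallest unipotent class $\mathcal C_w$ meeting $BwB$, and its codimension is the length of $w$. Thus equality holds in \eqref{eq:dim} exactly when $\exp X_1\in\mathcal C_w$. Hohl and Jakob \cite[Theorem 1.2.1]{HJ} prove that a connection with this formal type at $\infty$, and with a regular singularity of monodromy in $\mathcal C_w$ at $0$, is physically rigid.
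\end{secnumber}

\begin{prop}\label{p:stable}
Let $G$ be semisimple, with a grading as in \ref{intro:theta} on each simple factor. If $X$ is stable, and $\Theta(X)$ is cohomologically rigid and solvable, then \eqref{eq:F} has a solution for $A_X$.
\end{prop}

\begin{proof}
We apply Theorem \ref{t:qp}. Its hypotheses hold on each simple factor of the adjoint group by \ref{sss:rigid}, and only physical rigidity for $G$ needs comment. An isomorphism between the $G_{\ad}$-connections induced by two matrices in $\fg[x]$ with nilpotent residues lies in $G_{\ad}(\bK[x])$. It lifts to $G(\bK[x])$ because $\mathbb A^1$ is simply connected.
\end{proof}

To treat $s_0=0$ we use Springer theory. Let $\bO$ be the orbit of a nilpotent element $e$, let $\mathcal B_e$ be its Springer fibre, and put $n=\dim\mathcal B_e$. Thus $\dim\fg^e=\dim\ft+2n$. The Springer representation of $\bO$ with trivial local system occurs exactly once in $\operatorname{Sym}^n\ft^*$, and not in lower degree. Call this copy $E_\bO$. It injects into $\rH^{2n}(\mathcal B_e)$. It is spanned by the $T$-equivariant classes of the components of $\overline{\bO\cap\fn}$ in the nilradical $\fn$ of $\Lie B$. See \cite{Hotta} and \cite[\S\S6.5, 7.4]{CG}.

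\begin{lemma}\label{l:Springer}
Suppose that the grading has stable vectors. Then the product $\delta_0$ of the positive roots of $G_0$ lies in $E_\bO$ for some orbit $\bO$.
\end{lemma}

\begin{proof}
The polynomial $\delta_0$ generates the truncated induction to $W$ of the sign character of the Weyl group $W_0$ of $G_0$. By \cite[Theorem 1.5]{Lus09}, this is some $E_\bO$ whenever $W_0$ is conjugate to the group generated by a proper subset of the extended diagram of the dual root system. That condition holds if $G$ is simply laced or if $G_0$ is a Levi subgroup. It also holds for $A_1\tilde A_1\subset G_2$ and for $A_2\tilde A_2\subset F_4$. By the classification in \cite[\S7]{RLYG}, two cases remain.

The first is $A_1C_3\subset F_4$. Here $\delta_0$ has degree $10$. Only one irreducible representation of $W$ first occurs in this degree, namely $\phi_{9,10}$. It is the Springer representation of the orbit $A_1+\tilde A_1$.

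The second is type $B_r$ with $m=2r/k$. Here $G_0$ has type $D_{\lceil k/2\rceil}\times B_{\lfloor k/2\rfloor}\times A_{k-1}^{m/2-1}$. Expand the Vandermonde determinant in $k$ variables along its rows of even powers. One term is the product of the positive roots of $D_{\lceil k/2\rceil}\times B_{\lfloor k/2\rfloor}$. The terms are eigenvectors for distinct characters of the group of sign changes. Hence $\delta_0$ lies in the representation attached to the Levi subgroup $\GL_k^{m/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}\textnormal{(ii)}]
Let $\bO$ be the orbit of Lemma \ref{l:Springer}. Its centralizers have dimension $\dim\ft+2\deg\delta_0=\dim\fg_0$.

We first show that $\bO\subset\cN$. Let $e\in\bO$ and $f\in\fg$. The pair $(e,f)$ defines a section, over $\mathcal B_e$, of the vector bundle attached to the $B$-module
\[
\fn/\fg(\ge1)\ \oplus\ \fg/\fg(\ge1-m).
\]
The weights of this module are the positive roots of $\fg(0)$ and the roots in $\fg(-m)$. So the Euler class of the bundle is $\pm\delta_0$, which is nonzero on $\mathcal B_e$. The section therefore vanishes somewhere, and this gives \eqref{eq:cone}.

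Next let $X$ be stable. Let $B_0\subset G_0$ be the Borel subgroup with Lie algebra $(\Lie B\cap\fg(0))\oplus\fg(-m)$. It acts on $\fg_1/\fg(1-m)=\fg(1)$ through its quotient with Lie algebra $\Lie B\cap\fg(0)$. We let it act on $\fn$ through the same quotient. Then $g\mapsto(\Ad_g^{-1}X)_1$ is a section of the bundle $G_0\times^{B_0}\fn$.

Since $\delta_0$ is nonzero in the cohomology of $G_0/B_0$, so is the class of some component of $\overline{\bO\cap\fn}$. The section must meet the corresponding subvariety of the bundle. Thus a conjugate $X'$ of $X$ has $X_1'\in\overline\bO$. As $G_0/B_0$ is proper, the conjugating element can be taken in $G_0(\cO)$.

Now \eqref{eq:dim} forces $X'_1\in\bO$, and it is an equality for $X'$. So $\Theta(X')$ is cohomologically rigid, and $\exp\bO=\mathcal C_w$. By \ref{sss:rigid}, every cohomologically rigid $\Theta(X)$ with $X$ stable then has $X_1\in\bO\subset\cN$. Propositions \ref{p:solvable} and \ref{p:stable} complete the proof.
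\end{proof}

\subsection{Arbitrary vectors}
Assume that $s_0\ge1$, so that $\fg_0=\fg(0)$. Let $\cL^k\subset\fg[x]$ be the sum of the spaces $x^j\fg(l)$ with $l+mj=k$. For $k\ge0$, evaluation at $x=1$ identifies $\cL^k$ with $\fg_k$. The operator $D=x\,d/dx$ preserves $\cL^k$ and vanishes on $\cL^0$.

\begin{lemma}\label{l:positivity}
Let $Y\in\fg_1$ be semisimple, and let $Z$ be the connected centralizer of the pair $(Y_1,Y_{1-m})$ in $G$, with Lie algebra $\fz$. Then $Z$ is reductive, and for $\nabla=D+\ad A_Y$ we have
\[
\cL^{\ge1}=\nabla(\cL^{\ge0})+(\fz\cap\fg(\ge1)).
\]
\end{lemma}

\begin{proof}
Work over $\mathbb C$, with a compact form for which $\fg(l)^*=\fg(-l)$. The orbit $G_0Y$ is closed. By the Kempf--Ness theorem, we may assume that $[Y,Y^*]=0$. The centralizer $\fl$ of $Y$ is then stable under $*$, and $\fg_k=\fl_k\oplus[Y,\fg_{k-1}]$ is an orthogonal decomposition. Also $\fz=\bigoplus_k\fl\cap\fg(k)$ is stable under $*$, so $Z$ is reductive.

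On $\cL^k\simeq\fg_k$ the operator $D$ is positive semidefinite, with kernel $\fg(k)$. Its compression to $\fl_k$ is therefore Hermitian, with kernel $\fz\cap\fg(k)$. Hence
\[
\cL^k=[A_Y,\cL^{k-1}]+D\fl_k+(\fz\cap\fg(k)).
\]
For $\xi\in\fl_k$ we have $D\xi=\nabla\xi$. For $\xi\in\cL^{k-1}$ we have $[A_Y,\xi]=\nabla\xi-D\xi$, where $D\xi$ lies in $\cL^{k-1}$ and vanishes if $k=1$. The lemma follows by induction on $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}\textnormal{(i)}]
The connection $\Theta(X)$ is solvable by Proposition \ref{p:solvable}. Solvability and the existence of a solution of \eqref{eq:F} are both invariant under gauge transformations in $G(\bK[x])$.

Let $Y\in\fg_1$ be the semisimple part of $X$. By the graded Jacobson--Morozov theorem, some cocharacter $\nu$ of $G_0$ fixes $Y$ and has weight $2$ on $X-Y$. In any representation, $\Theta(Y)$ is the associated graded of $\Theta(X)$ for the filtration defined by $\nu$. So $\Theta(Y)$ is solvable.

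Let $\xi\in\cL^{\ge0}$ have $\nu$-weight $i>0$. The gauge transformation $\exp\xi$ preserves $\cL^{\ge1}$. Applied to $A_Y$ plus terms of positive weight, it changes the part of weight $i$ by $-\nabla\xi$ and leaves the lower weights unchanged. By Lemma \ref{l:positivity} and induction on $i$, the matrix $A_X$ is therefore equivalent to $A_Y+N$, with $N\in\fz$ nilpotent.

Since $\cl$ normalizes $Z$, a maximal torus $T_1$ of the stabilizer of $Y$ in $G_0$ is a maximal torus of $Z$. Conjugating by $G_0$ and then by $Z$, we may assume that $T_1\subset T$, and that $N$ lies in an $\mathfrak{sl}_2$-triple of $\fz$ whose neutral element is in $\Lie T_1$. Put $M=Z_G(T_1)$. Then $Y$ lies in $[\fm,\fm]$, is semisimple, and has zero centralizer in $[\fm,\fm]_0$. So $Y$ is stable for $M_{\rm der}$, whose simple factors again have $s_0\ge1$. Proposition \ref{p:stable} gives a solution $\varphi\in M_{\rm der}(\cA)$ of \eqref{eq:F} for $A_Y$.

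Both $N$ and $N'=\Ad_\varphi^{-1}(p\,\sigma(N))$ lie in the Lie algebra of the algebraic group of automorphisms of $\Theta(Y)$ over $\cA$. They belong to triples with the same neutral element, since that element is fixed by $\sigma$ and by $\varphi$. By Malcev's observation, some automorphism $g$ satisfies $\Ad_gN=N'$. Then $\varphi g$ solves \eqref{eq:F} for $A_Y+N$.
\end{proof}

\subsection{Airy connections}
Choose $c$ with $c^{h+1}=\lambda^h$ and put $y=cx$. After conjugation by $\check\rho(c)$, the connection $\Ai(X,\lambda)$ becomes
\[
d+(X_1+yX_{1-h})\,dy=\nabla_A,\qquad A=(cx)X_1+(cx)^2X_{1-h}.
\]

\begin{proof}[Proof of Theorem \ref{t:main}\textnormal{(iii)}]
In the adjoint group, the pullback by $y=s^h$ is formally equivalent at $\infty$ to $d+sX\,dy$. So the exponents are rational. The adjoint connection has no horizontal sections, and its irregularity is $\sharp\Phi\,(h+1)/h=\dim\fg$. As in \ref{sss:rigid}, this gives \eqref{eq:R}. The connection is physically rigid by \cite[Theorem 1.3.1]{HJ}. By Theorem \ref{t:qp}, it remains to prove solvability.

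If $|\lambda|\le|\pi|^{1+1/h}$, then $A$ is $1$-bounded with $A_0=0$. The set of such series is stable under Lemma \ref{l:descent}(iii) with $v=0$, and \ref{sss:iterate} applies.

Now let $p\nmid n=h+1$, and put $\kappa=h/n$. Let $\fg^{(j)}$ be the grading by height modulo $n$. Our $A$ belongs to the set of $\kappa$-bounded series with $A_0=0$ and $A_j\in\fg^{(j)}$. We show that this set is stable under antecedents.

The gradings $\fg^{(j)}$ and $\fg^{(pj)}$ both have $\ft$ as their part of degree zero. Their Kac coordinates are therefore positive, with weighted sum $h+1$. So one special node has coordinate $2$ and all other nodes have coordinate $1$. The extended affine Weyl group permutes the special nodes transitively, so the two gradings are conjugate under $W$. Hence there is $g\in N_G(T)(\bZ)$ with $\Ad_g\tilde A_j\in\fg^{(j)}$ for all $j$.

If $j\ge1$ and $0\ne\fg(l)\subset\fg^{(j)}$, then $l+hj$ is positive and divisible by $n$. Thus $l/n\ge1-\kappa j$. So Lemma \ref{l:descent}(iii) applies with $v=\check\rho/n$, and \ref{sss:iterate} gives solvability.
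\end{proof}

\begin{proof}[Proof of the last assertion of Theorem \ref{t:main}]
Suppose that a Frobenius structure exists. Then the connection is solvable, so its solutions at $0$ converge for $|y|<|c|$, where $|c|>|\pi|$. Put $\partial=d/dy$. In the adjoint representation, the Taylor coefficients of the inverse of a fundamental solution are the matrices of $(\partial+X_1+yX_{1-h})^k/k!$ at $y=0$. Convergence beyond radius $|\pi|$ forces the numerators to tend to $0$. Hence the $p$-curvature $\psi$ of the reduction modulo $p$ is nilpotent at $y=0$. We show that this is false.

We now work in characteristic $p$. Since $p\nmid h$, the prime $p$ is very good for $G$, and the reduction of $X$ is regular semisimple \cite{RLYG}. Let $\ft_X$ be its centralizer, and put $y=s^h$. Apply the gauge transformation $\check\rho(s)$, and then remove the components outside $\ft_X$ order by order. The connection becomes $\partial+sX+f$, with $f\in s^{-h}\ft_X[[s^{-1}]]$.

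Since $1/h=-1$ in $\mathbb F_p$, Wilson's theorem gives $\partial^{p-1}s=-s^{1-h(p-1)}$. Both $f^{[p]}$ and $\partial^{p-1}f$ are $O(s^{-ph})$. With $r=(p-1)(h+1)$, it follows that $\psi$ is conjugate to
\[
s^p\bigl(X^{[p]}-s^{-r}X+O(s^{-r-1})\bigr).
\]
The element $X^{[p]}\in\ft_X$ is regular. So the differentials of the basic invariant polynomials at this point span $\ft_X^*$. Choose a basic invariant $P$, of degree $d\le h$, whose differential at $X^{[p]}$ does not vanish on $X$. Then $P(\psi)$ has a nonzero term in $s^{pd-r}$.

As $\psi$ is horizontal, $P(\psi)$ is a polynomial in $y^p=s^{ph}$. Since $pd-r<ph$, the term just found is its constant term. Thus $P(\psi(0))\ne0$, and $\psi(0)$ is not nilpotent.
\end{proof}

\end{document}
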